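\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{define}[theorem]{Definition}
\newtheorem{example}{EXAMPLE}[section]
\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill$\square$\medskip}

\begin{document}
\begin{frontmatter}
\title{Asymptotically Optimal Existence of Hypersurfaces with Prescribed
Singularities: Case of Arbitrary Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

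\begin{abstract}
We prove that, for any finite list of isolated singularity types, there
is an irreducible hypersurface of degree $d$ in $\PP^n$ with prescribed
numbers of singular points of these types, provided that the total
Tjurina number is at most $d^n/n!-O(d^{n-1/2})$. The equisingular family
is smooth of the expected dimension at this hypersurface, and for such
families the leading term is best possible. For plane curves the result
also covers topological types. The proof degenerates clusters of singular
points to multiple roots of univariate polynomials, and then solves a
regular system with one smoothing parameter for each condition.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Which collections of singular points occur on a complex projective
hypersurface of a given degree is a classical question. Severi \cite{Se}
answered it for nodal plane curves. Already for cusps no complete answer
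is known, and the systematic theory concentrates on \emph{T-smooth}
families, those that are smooth of the expected codimension. A singular
point of type $S$ is expected to impose $\tau(S)$ conditions. Here
$\tau(S)$ is the Tjurina number if $S$ is an analytic type, and the
invariant $\tau^{es}$ if $S$ is a topological type of plane curve
singularity. A nonempty T-smooth family of degree $d$ in $\PP^n$, with
$k_i$ points of type $S_i$, must therefore satisfy
\begin{equation}\label{necessary}
\sum_i k_i\,\tau(S_i)\le\binom{n+d}{n}-1=\frac{d^n}{n!}+O(d^{n-1}).
\end{equation}
A basic goal, formulated in the survey \cite{GS}, is a numerical
sufficient condition that applies to arbitrary singularities and is
\emph{asymptotically optimal}, meaning that it has the same leading term
as (\ref{necessary}).

Such conditions are known for nodes and cusps \cite{Sh93}, and for simple
singularities in every dimension \cite{SW,We}. Special constructions for
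ordinary and semi-quasihomogeneous plane singularities are described in
\cite{GS}. For arbitrary plane singularities, Greuel, Lossen and Shustin
\cite{GLS98} reached the right order of growth. Shustin \cite{Sh04}
improved their result to the condition that the total Milnor number be
at most $(d^2-2d+3)/9$. These universal results rest on linear
interpolation, which fixes the position of each point and further
coefficients that could have moved. It therefore spends more than
$\tau(S)$ conditions on a point. To our knowledge, no asymptotically
optimal condition for arbitrary types was known, even in the plane.

Li and Zhi \cite{LZ}, extending Rump and Graillat \cite{RG}, avoid a
similar waste when they certify a multiple root of breadth one. They
leave the root and its dual basis as unknowns. They then add smoothing
parameters, the low-order coefficients of a univariate polynomial, in
exactly the number that makes the enlarged system square and regular.
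We use this idea for singularities of any kind, after a degeneration
that replaces them by roots of breadth one.

\paragraph{\bf Main contribution}
We obtain the optimal leading term for all types and in all dimensions.

\begin{theorem}\label{main}
Let $n\ge2$, and let $S_1,\dots,S_r$ be analytic types of isolated
hypersurface singularities in $n$ variables. If $n=2$, topological types
are also allowed. There is a constant $C$, depending only on $n$ and the
types, such that whenever
\begin{equation}\label{sufficient}
\sum_{i=1}^r k_i\,\tau(S_i)\le\frac{d^n}{n!}-C\,d^{\,n-1/2},
\end{equation}
some irreducible hypersurface of degree $d$ in $\PP^n$ has exactly $k_i$
singular points of type $S_i$ for each $i$ and no other singularities.
The corresponding equisingular family is T-smooth at this hypersurface.
\end{theorem}

In particular, the largest number of points of type $S$ in a T-smooth
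family is $d^n/(n!\,\tau(S))+O(d^{n-1/2})$.

We write a polynomial as $\sum_\alpha x^\alpha F_\alpha(y)$ and scale the
$F_\alpha$ to zero at very different rates. In the limit, a suitable
cluster of $K$ singular points becomes a list of multiple roots of the
$F_\alpha$, with total multiplicity $K\tau(S)+1$. The coefficients that
unfold these roots are the smoothing parameters. Clusters can then be
packed by univariate interpolation.

Removing one layer after another follows Hirschowitz's m\'ethode d'Horace
\cite{Hi}, and letting a point approach a layer comes from its
differential form, due to Alexander and Hirschowitz \cite{AH}. We apply
both to nonlinear conditions. Multiplying singular points by a
substitution $y\mapsto y^r$ is a known device; see Hirano \cite{Ha}.

\paragraph{\bf Structure of the paper}
Section \ref{pre} collects facts on singularity types and limits.
Section \ref{reduce} reduces one singular point to conditions of breadth
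one. In Section \ref{regular} we build clusters, show that they give
regular systems, and prove Theorem \ref{main}.

\section{Notation and Preliminaries}\label{pre}

Put $m=n-1$ and use coordinates $x_1,\dots,x_m,y$. We call $y$ the
\emph{ordinate}. Let $\cO$ be the ring of power series at a point, with
maximal ideal $\mm$. For a germ $f$ of type $S$, let $I(f)$ be the Tjurina
ideal $(f,\partial f)$ in the analytic case and Wahl's equisingularity
ideal in the topological case. Its colength is $\tau=\tau(S)$. We use the
following standard facts.

\begin{lemma}[{\cite{Wa}, \cite[Sections I.2 and II.2]{GLS07}}]\label{types}
For large $s$, having type $S$ depends only on the class modulo $\mm^s$.
The classes of type $S$ form a smooth locally closed subvariety of
$\cO/\mm^s$, contained in $\mm^2/\mm^s$ and invariant under units and
changes of coordinates. Its tangent space at $f$ is $I_0(f)/\mm^s$ for an
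ideal $I_0(f)\supseteq\mm^s$. The ideal $I(f)$ is the direct sum of
$I_0(f)$ and the $n$-dimensional span of the partial derivatives of $f$.
\end{lemma}

We fix such an $s>\tau$ and an irreducible component $\Sigma$ of this
variety. It has codimension $\tau+n$ and the same invariance, since the
groups are connected. An \emph{$S$-point} of a polynomial $F$ is a point
at which the jet of $F$ lies in $\Sigma$.

Such points $p_1,\dots,p_N$, possibly of different types, are
\emph{regular} for a space $W$ of polynomials if
$W\to\bigoplus_i\cO_{p_i}/I(F,p_i)$ is onto. By Lemma \ref{types}, this
says that the jet conditions, with $F$ varying in $F+W$ and the $p_i$
moving freely, are transversal. Regularity for the polynomials of degree
at most $d$ implies T-smoothness in degree $d$.

The \emph{rows} of $F=\sum_\alpha x^\alpha F_\alpha(y)$ are the
polynomials $F_\alpha$. For a set $B$ of row indices, $\sigma_B(t)$
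multiplies the rows in $B$ by $t$. It fixes the other rows and any
auxiliary coordinates. For a constructible set $X$, define
\[
L_B(X)=\{\lim v_\nu:\ \sigma_B(t_\nu)v_\nu\in X,\ 0\ne t_\nu\to0\}.
\]
This is the fibre at $t=0$ of the closure of
$\{(t,v):t\ne0,\ \sigma_B(t)v\in X\}$. It is closed, increases with $X$,
and is invariant under $\sigma_B$. It keeps every symmetry of $X$ that
commutes with $\sigma_B$. If $X$ has pure dimension, then $L_B(X)$ is
empty or has the same pure dimension.

\begin{lemma}\label{oneshot}
Given $B_1,\dots,B_e$ and finitely many constructible sets $X$, there are
positive integers $w_i$ with the following property. Put
$\sigma(t)=\prod_i\sigma_{B_i}(t^{w_i})$. For each of the sets $X$, the
iterated limit $L_{B_e}\cdots L_{B_1}(X)$ is the fibre at $t=0$ of the
closure of $\{(t,v):t\ne0,\ \sigma(t)v\in X\}$. Every point of this fibre
is a limit of points $v_t$, defined for all small $t\ne0$, with
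$\sigma(t)v_t\in X$.
\end{lemma}
\begin{proof}
Each limit is the zero set of an initial ideal. After homogenizing, an
iterated initial ideal is the initial ideal for one weight vector, provided
each weight is small enough relative to the preceding ones
\cite[Proposition 1.13]{St}. The last assertion holds because $t$ is an
open map on each component of the closure, and $X$ is dense in
$\overline X$.
\end{proof}

\begin{lemma}\label{lift}
Let $\cY$ be an irreducible subvariety of $\CC\times\CC^N$ on which the
first coordinate $t$ is not constant. Let $\cY^\circ\subseteq\cY$ be open
and dense, and let $X$ be a component of the fibre $t=0$. There are
$e\ge1$ and a dense open set $X^\circ\subseteq X$ with this property. For
each $v\in X^\circ$ there is a holomorphic map $\phi(\eta,u)$, defined near
the origin, such that $\phi(0,\cdot)$ is a local isomorphism onto $(X,v)$
and $(\eta^e,\phi(\eta,u))\in\cY^\circ$ for $\eta\ne0$.
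\end{lemma}
\begin{proof}
Choose a divisor $X'$ over $X$ in the normalization of $\cY$. At a general
point of $X'$, the normalization and $X'$ are smooth and $X'\to X$ is a
local isomorphism. Near that point, the preimage of
$\cY\setminus\cY^\circ$ lies in $X'$, and $t=\eta^e$ for a local equation
$\eta$ of $X'$. Complete $\eta$ to coordinates $(\eta,u)$.
\end{proof}

\begin{define}
Let $R$ be a finite-dimensional local $\CC$-algebra and $E$ a finite
$R$-module. An irreducible subvariety $X\subseteq E$ is \emph{modular} if
its tangent space at a general point is a submodule.
\end{define}

\begin{remark}\label{modular}\rm
We shall use three consequences.
\begin{enumerate}
\item[(a)] In Lemma \ref{lift}, suppose that $X$ is a subvariety of
codimension $c$ in $E$. Suppose also that the tangent spaces to the fibres
of $\cY^\circ$ project into submodules of $E$ of codimension at least $c$.
Then $X$ is modular. Indeed, the image of $\partial\phi/\partial u$ at
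$\eta=0$ lies in a limit of these submodules, and equals it by dimension.
The module structure may vary continuously along $\cY$.
\item[(b)] Let $E=E'\oplus E''$, and let $X$ be modular and invariant under
scaling $E'$. Then $X$ is invariant under multiplying $E'$ by units of $R$.
Indeed, the vector fields $(v',v'')\mapsto(gv',0)$, $g\in R$, are tangent
to $X$, and every unit is an exponential.
\item[(c)] By (b), a modular cone in $\CC[y]/(y^s)$ is an ideal $(y^\ell)$.
\end{enumerate}
\end{remark}

\section{Reduction of a Singular Point to Breadth One}\label{reduce}

Fix $H$ and $q\ge s$, and let $\cA=\{\alpha\in\NN^m:|\alpha|\le H\}$. Let
$V$ be the space of polynomials whose rows are indexed by $\cA$ and have
degree less than $q$. Let $Z_b\subseteq V$ consist of those having an
$S$-point with ordinate $b$ and with all $x_i\ne0$.

A \emph{$k$-block} is the set of $\alpha\in\cA$ with given
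$\alpha_1,\dots,\alpha_k$. Thus the $m$-blocks are the single rows. We list
first all $1$-blocks, then all $2$-blocks, and so on. The $k$-blocks are
listed by increasing $\alpha_k$, and for equal $\alpha_k$ by
\emph{decreasing} lexicographic order of $(\alpha_1,\dots,\alpha_{k-1})$.
This order is invariant under translation.

Limits are always taken in this order. We write $L^k$ for the iterated
limit through the last $k$-block, with $L^0$ the closure, and $L=L^m$. We
write $L^{<B}$ for the iterated limit over all blocks before $B$. For rows
$\rho,\rho'$, we write $L_{[\rho,\rho')}$ for the limit over the rows from
$\rho$ up to but excluding $\rho'$. If $B$ is a $k$-block, $F^{\ge B}$
denotes $F$ with all earlier $k$-blocks set to zero.

For $0\le k\le m$ put
\[
\Gamma_k=\{0,\dots,s-1\}^k,\qquad
R_k=\CC[[x_{k+1},\dots,x_m,y]]/\mm^s,\qquad E_k=R_k^{\Gamma_k},
\]
and let $\Gamma=\Gamma_m$. An \emph{offset} is a vector $a\in\NN^m$ with
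positive entries and $a+\Gamma\subseteq\cA$. Let
$p=(p_{k+1},\dots,p_m,b)$ with all $p_i\ne0$. We define
$j_k(F;a,p)\in E_k$ as follows: its component $\gamma$ is the Taylor
expansion at $p$ of the coefficient of
$x_1^{a_1+\gamma_1}\cdots x_k^{a_k+\gamma_k}$ in $F$. The map $j_k$ is onto
even on polynomials supported on the rows $a+\Gamma$. Hence any small
change of the jet is produced by a small change of these rows. We call
this \emph{adjusting} $F$.

\begin{define}
A \emph{$k$-state} is a modular cone $\cC\subseteq E_k$ of codimension
$\tau+n-k$ that is invariant under automorphisms of $R_k$ and under scaling
each component, and whose component $\gamma=0$ lies in $\mm^2$.
\end{define}

By Lemma \ref{types}, $\overline\Sigma$ is a $0$-state. By Remark
\ref{modular}(b), a state is invariant under multiplying any component by a
unit.

Let $\cC$ be a $(k-1)$-state, where $1\le k\le m$, and write $x=x_k$. View
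$f\in E_k$ as a $\Gamma_{k-1}$-tuple of polynomials in $x$ of degree less
than $s$ over $R_k$. Let $\mathbf 1_0$ be the tuple with $1$ in position $0$
and zeros elsewhere. For $u\in R_k$, let $u*f$ denote $f$ with its entry in
position $0$ multiplied by $u$. For $\xi\ne0$, let
\[
\theta_\xi(u,f)\in E_{k-1}\quad\text{be the Taylor expansion of }\
u\mathbf 1_0+xf\ \text{ at }x=\xi .
\]
The map $f\mapsto\theta_\xi(0,f)$ is $R_k$-linear and onto. Therefore
\[
\cZ_u=\overline{\{(\xi,\eps,f):\xi\ne0,\ \theta_\xi(\eps u,f)\in\cC\}}
\]
is irreducible. If $u$ is a unit, then $\cZ_u=u*\cZ_1$.

The next lemma trades one coordinate of the singular point for one
condition.

\begin{lemma}\label{gain}
The fibre of $\cZ_1$ at $\xi=0$ is nonempty and lies in $\eps=0$. Each of its
components $\cD\subseteq E_k$ is a modular cone of codimension $\tau+n-k$.
It is invariant under automorphisms of $R_k$ and under $f\mapsto u*f$ for
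units $u$, and its component $0\in\Gamma_k$ lies in $\mm^2$.
\end{lemma}
\begin{proof}
The fibre contains the origin and is a divisor in $\cZ_1$. Let $f_0$ be the
entry of $f$ in position $0$, and let $z$ be any variable of $R_k$. Since
$\eps+xf_0$ is singular at the point $(\xi,0)$, at that point we have
\[
\eps+\xi f_0=0,\qquad f_0+\xi\,\partial_xf_0=0,\qquad \partial_zf_0=0 .
\]
These equations hold on all of $\cZ_1$. At $\xi=0$ they give $\eps=0$ and
the assertion about $\mm^2$. Since $\cC$ has codimension $\tau+n-k+1$, a
dimension count gives the codimension of $\cD$.

Now regard $\cD$ as a component of the fibre $\eps=0$. Put
$F=\eps\mathbf 1_0+xf$, and let $T$ be the tangent space of $\cC$ at the jet
of $F$. At a general point of $\cZ_1$, a tangent vector $(\delta\xi,g)$ to
the fibre of $\eps$ satisfies
\[
\theta_\xi(0,g)\in T+\CC\,\partial_xF .
\]
Invariance of $\cC$ under automorphisms gives
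$\mm\cdot\partial_xF\subseteq T$. So this condition defines a submodule of
codimension at least $\tau+n-k$, and $\cD$ is modular by Remark
\ref{modular}(a).

The variety $\cZ_1$ is invariant under automorphisms of $R_k$, under scaling
$(\eps,f)$, and under scaling $(\eps,f_0)$. These groups are connected, so
they preserve $\cD$. Remark \ref{modular}(b) gives invariance under $u*$.
\end{proof}

\begin{theorem}\label{states}
There are $k$-states $\cC_k$, $0\le k<m$, independent of $H$ and $q$, with
the following property. Let $a$ be an offset, and let $B$ be a
$(k+1)$-block that precedes all $(k+1)$-blocks meeting $a+\Gamma$. If
$j_k(F^{\ge B};a,p)\in\cC_k$ for a point $p$ with ordinate $b$, then
$F\in L^{<B}(Z_b)$.
\end{theorem}
\begin{proof}
It suffices to prove that
\begin{equation}\label{Pk}
j_k(F;a,p)\in\cC_k\quad\Longrightarrow\quad F\in L^k(Z_b).
\end{equation}
Indeed, use Lemma \ref{oneshot} for the $(k+1)$-blocks before $B$. Once
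scaled by $\sigma(t)$, these blocks contribute $o(1)$ to the jet. Adjusting
gives $F_t\to F$ with $j_k(\sigma(t)F_t;a,p)=j_k(F^{\ge B};a,p)$, and
(\ref{Pk}) applies to $\sigma(t)F_t$.

For $k=0$, (\ref{Pk}) holds with $\cC_0=\overline\Sigma$. Let $0<k<m$, and
apply Lemma \ref{gain} to $\cC_{k-1}$ to obtain $\cD$. Starting from $\cD$,
take the limits under scaling the components of $E_k$, in the order of the
$k$-blocks, and choose an irreducible component each time. By Remark
\ref{modular}(a), the result $\cC_k$ is a $k$-state.

Let $B$ now be the $k$-block $(a_1,\dots,a_{k-1},a_k-1)$, and write $x=x_k$.
By our choice of order, the coefficients of $F^{\ge B}$ that enter $j_{k-1}$
form a tuple
\begin{equation}\label{shape}
x^{a_k-1}(u\mathbf 1_0+xf).
\end{equation}
Here $u$ is the block $B$, and $j_k(F;a,p)$ is the class of $f$ modulo
$(x^s,\mm_p^s)$.

Suppose that this class lies in $\cD$ and that $u(p)\ne0$. As
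$\cZ_u=u*\cZ_1$ and $u*\cD=\cD$, there are points
$(\xi_\nu,\eps_\nu,f_\nu)\in\cZ_u$ with $\xi_\nu\eps_\nu\ne0$ that tend to
$(0,0,j_k(F;a,p))$. Reduction modulo $((x-\xi)^s,\mm_p^s)$ is continuous in
$\xi$ and is onto on the rows $a+\Gamma$. So there are $F_\nu\to F$,
differing from $F$ only in these rows, whose tuple $f$ reduces to $f_\nu$
for $\xi=\xi_\nu$.

The factor $x^{a_k-1}$ is a unit at $\xi_\nu$. By the theorem for $k-1$, we
get $\sigma_B(\eps_\nu)F_\nu\in L^{<B}(Z_b)$. Hence
$F\in L_BL^{<B}(Z_b)$. This set is closed, so the assumption $u(p)\ne0$ can
be dropped, and it contains all of $j_k^{-1}(\cD)$. The remaining
$k$-blocks either preserve such a preimage or scale one component of $E_k$.
This proves (\ref{Pk}).
\end{proof}

We say that $F$ is \emph{$a$-singular at $b$} if
$j_{m-1}(F;a,(\xi,b))\in\cC_{m-1}$ for some $\xi\ne0$. This property is
unaffected by a local change of the coordinate $y$.

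The state $\cC_{m-1}$ has codimension $\tau+2$, and Lemma \ref{gain}
recovers only one of the two extra conditions. We recover both by attaching
the singular point to a simple root of the preceding row. From now on
$x=x_m$, $\cC=\cC_{m-1}$, and $E_m=(\CC[y]/(y^s))^\Gamma$.

\begin{lemma}\label{anchor}
The variety
\[
\cZ=\overline{\{(\xi,\beta,\eps,f):\xi\ne0,\
\theta_\xi(\eps(y+\beta),f)\in\cC\}}
\]
contains a divisor on which $\xi=\beta=\eps=0$. This divisor is a modular
cone $\cC^*\subseteq E_m$ of codimension $\tau$.
\end{lemma}
\begin{proof}
The equation $\eps+\xi\,\partial_yf_0(\xi,0)=0$ holds on $\cZ$, so $\xi=0$
implies $\eps=0$. Suppose that no divisor lies in $\xi=\beta=0$. Then
intersecting $\cZ$ with $\xi=0$ and with $\beta=0$ gives the same cycle in
either order \cite[Theorem 2.4]{Fu}.

Let $D_i$, for $i=0,1$, be the cycle cut out by $\xi=0$ on $\cZ_{y^i}$. Both
lie in $\eps=0$. Over $\xi\ne0$, the divisor $\beta=0$ in $\cZ$ is the
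reduced variety $\cZ_y$. So intersecting first with $\beta=0$ gives $D_1$.
Over $\beta\ne0$, the variety $\cZ$ is the family $(y+\beta)*\cZ_1$, and its
divisor $\xi=0$ is $(y+\beta)*D_0$. By Lemma \ref{gain} this is the constant
family $D_0$. So the other order gives $D_0$, and $D_0=D_1$.

We compare multidegrees \cite[Chapter 8]{MS}. Let a two-dimensional torus
act on $E_{m-1}$ and $E_m$, giving every coefficient of $y^l$ the weight
$h+l\kappa$. It preserves $\cC$, whose multidegree $P(h,\kappa)$ is nonzero
because $P(1,0)=\deg\cC$. Give $\eps$ the weight $h+i\kappa$. Then
$(\eps,f)\mapsto\theta_\xi(\eps y^i,f)$ is an equivariant linear surjection.
Hence the fibres of $\cZ_{y^i}$ over $\xi\ne0$ have multidegree $P$, and so
does their flat limit $D_i$. As $D_i$ lies in $\eps=0$, its multidegree in
$E_m$ is $P/(h+i\kappa)$. Thus $D_0\ne D_1$, a contradiction.

So the divisor exists. It is a cone, and it has codimension $\tau$ in $E_m$
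by a dimension count. To see that it is modular, substitute $y-\beta$ for
$y$. This does not move the divisor, and the condition now concerns the jet
of $F=\eps y\mathbf 1_0+xf$ at $(\xi,\beta)$. For a tangent vector to a
fibre of $\eps$, with $f$-component $g$, the jet of $xg$ lies in
$T+\CC\,\partial_xF+\CC\,\partial_yF$, where $T$ is the tangent space of
$\cC$. This defines a submodule over $\CC[y]/((y-\beta)^s)$ of codimension
at least $\tau$. Apply Remark \ref{modular}(a).
\end{proof}

Let $e_m$ be the last unit vector of $\NN^m$. We order $\Gamma$ in the same
way as the rows.

\begin{theorem}\label{tile}
There are polynomials $\varphi_\gamma(y)$, $\gamma\in\Gamma$, of degree at
most $s$, whose orders $\ell_\gamma$ at $y=0$ satisfy
$\sum_\gamma\ell_\gamma=\tau$, with the following property. Let $\gamma^*$
be the last index with $\ell_{\gamma^*}>0$, and put
$\lambda=\ell_{\gamma^*}$. For an offset $a$ and $q>s$, put $\rho=a-e_m$,
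$\rho^*=a+\gamma^*$, and
\[
Y=\{(b,F):\ b\ne0,\ F_\rho(0)=0,\ F^{\ge\rho}\text{ is $a$-singular at }b\}.
\]
Suppose that $F_\rho=y$, that $F_{a+\gamma}=\varphi_\gamma$ for all $\gamma$
before $\gamma^*$, and that $y^\lambda$ divides $F_{\rho^*}$. Then
$(0,F)\in L_{[\rho,\rho^*)}(Y)$.
\end{theorem}
\begin{proof}
Suppose first that $F_\rho=y$ and $j_m(F;a,0)\in\cC^*$. Approach this point
of $\cC^*$ by points of $\cZ$ with $\xi\beta\eps\ne0$, and substitute
$y-\beta$ for $y$. Adjust the tuple $f$ in (\ref{shape}) modulo
$((x-\xi)^s,(y-\beta)^s)$, as in the proof of Theorem \ref{states}. This
shows that $(0,F)\in L_{\{\rho\}}(Y)$.

We now remove the components of $E_m$ one at a time, starting from
$X=\cC^*$. Let $X$ be a modular cone in the remaining components, and let
$\gamma$ be the first of them. The closure of the projection of $X$ to this
component is a modular cone, hence an ideal $(y^{\ell_\gamma})$ with
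$\ell_\gamma\le s$. Choose a general element of this ideal. Represent it by
a polynomial $\varphi_\gamma$ of order exactly $\ell_\gamma$, taking $y^s$ if
the ideal is zero.

A component $X_\varphi$ of the fibre of $X$ over $\varphi_\gamma$ is modular,
because its general tangent space is the kernel of the projection on a
tangent space of $X$. Its codimension in the later components is
$\operatorname{codim}X-\ell_\gamma$. Let $X'$ be a component of the limit of
$tX_\varphi$ as $t\to0$. By Remark \ref{modular}(a), it is a modular cone of
the same codimension. Since $(t\varphi_\gamma,tX_\varphi)\subseteq X$, the
limit of $X$ under scaling the component $\gamma$ contains
$\{\varphi_\gamma\}\times X'$. Continue with $X'$.

The codimension starts at $\tau$ and ends at $0$, so $\sum\ell_\gamma=\tau$.
When $\gamma^*$ is reached, $X$ has codimension $\lambda$ and projects into
$(y^\lambda)$. It is therefore the product of $(y^\lambda)$ with all later
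components. Rows outside $a+\Gamma$, other than $\rho$, are unconstrained
throughout.
\end{proof}

\begin{example}\rm
For a plane cusp, $\tau=2$. Consider
\[
F=16c^3y+x\,(y^2-6cy-3c^2)+x^2,\qquad c\ne0 .
\]
Its discriminant in $x$ is $(y-c)^3(y-9c)$, so $F$ has a cusp at $(4c^2,c)$.
As $c\to0$, the rescaled rows tend to $y$, $y^2$ and $1$. The cusp is
attached to the simple root of the first row, and it uses the two smoothing
parameters $-6c$ and $-3c^2$ in the second row. The polynomial $F(x,y^2)$
has two cusps, attached to a double root, and uses a root of order four.
\end{example}

\section{Regular Systems and Existence of Hypersurfaces}\label{regular}

The simple root in Theorem \ref{tile} costs one condition. We avoid paying
for it again by attaching new singular points to the root $y^\lambda$ left
by the previous one. As in the example, a root of order $\lambda$ carries
$\lambda$ new points.

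Fix $G\ge1$ and a row $\rho$ with positive entries, and put
\[
r_g=\lambda^g,\quad \rho_g=\rho+g(\gamma^*+e_m),\quad a_g=\rho_g+e_m,\quad
K=r_0+\dots+r_{G-1}.
\]
Assume $|\rho|+msG\le H$, so that $a_0,\dots,a_{G-1}$ are offsets. Define
$\overline F$ by
\[
\overline F_{\rho_g}=y^{r_g}\quad(0\le g\le G),\qquad
\overline F_{a_g+\gamma}=\varphi_\gamma(y^{r_g})\quad
(0\le g<G,\ \gamma\text{ before }\gamma^*),
\]
with all other rows equal to $1$. Let $\ell(\alpha)$ be the order of
$\overline F_\alpha$ at $0$. Since $\rho_{g+1}=a_g+\gamma^*$ and
$r_{g+1}=r_g\ell_{\gamma^*}$, we have
\begin{equation}\label{total}
\sum_\alpha\ell(\alpha)=K\tau+1 .
\end{equation}
We call $\ell$ the \emph{cluster} placed at $\rho$. Changing $\rho$ translates
it.

Let $q\ge sK+1$. Let $\widetilde Z$ be the set of $(p_1,\dots,p_K,F)$ such
that $F\in V$, $F_\rho(0)=0$, and the $p_i$ are $S$-points of $F$ with nonzero
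coordinates and distinct ordinates $y_i$. Let $Z$ be its image under the map
to $(z,F)$, where $z=(y_1,\dots,y_K)$. The defining conditions depend only on
the rows modulo
\[
Q_z=y\prod_i(y-y_i)^s .
\]

\begin{theorem}\label{cluster}
For $q=sK+1$, the set $L(Z)$ contains a point $(0,F)$ whose rows have the
orders $\ell(\alpha)$ at $y=0$.
\end{theorem}
\begin{proof}
Reduction modulo $Q_z$ is continuous and commutes with scaling rows. At $z=0$
it preserves the orders $\ell(\alpha)$, which are at most $sK$. So we may work
with a $q$ large enough for all the interpolations below.

Divide the coordinates of $z$ into generations $0,\dots,G-1$, of sizes
$r_0,\dots,r_{G-1}$. For $0\le g\le G$, let $Y_g$ be the set of $(z,F)$ with
these properties:
\begin{enumerate}
\item[(i)] The rows before $\rho_g$ are those of $\overline F$, and the
ordinates of the generations before $g$ are zero.
\item[(ii)] The rows from $\rho_g$ on are polynomials in $y^{r_g}$, and
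$F_{\rho_g}(0)=0$.
\item[(iii)] The other ordinates are distinct and nonzero. For $h\ge g$, those
of generation $h$ form a set invariant under the $r_g$-th roots of unity, and
$F^{\ge\rho_g}$ is $a_h$-singular at each of them.
\end{enumerate}

First, $Y_0\subseteq L^{<\rho}(Z)$. Indeed, let $(z,F)\in Y_0$. By Theorem
\ref{states} and Lemma \ref{oneshot}, there are $F_{i,t}\to F$ with
$\sigma(t)F_{i,t}\in Z_{y_i}$, for one common $\sigma(t)$. The Chinese
remainder theorem, applied to each row, gives $F_t\to F$ with
$F_t\equiv F_{i,t}$ modulo $(y-y_i)^s$ and $F_t\equiv F$ modulo $y$. Then
$(z,\sigma(t)F_t)\in Z$.

Next, $Y_{g+1}\subseteq L_{[\rho_g,\rho_{g+1})}(Y_g)$. Let $(z,F)\in Y_{g+1}$,
and write $F^{\ge\rho_g}(x,y)=P(x,y^{r_g})$. The polynomial $P$ satisfies the
hypotheses of Theorem \ref{tile} with $a=a_g$. Let $\sigma(t)$ now scale the
rows in $[\rho_g,\rho_{g+1})$, as in Lemma \ref{oneshot}. We obtain
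$(b_t,P_t)\to(0,P)$, with $P_t$ supported on the rows from $\rho_g$ on, such
that $b_t\ne0$, the row $\rho_g$ of $P_t$ vanishes at $0$, and $\sigma(t)P_t$
is $a_g$-singular at $b_t$.

As $t\to0$, the polynomial $\sigma(t)P_t$ tends to $P^{\ge\rho_{g+1}}$. For
$h>g$, the latter is $a_h$-singular at the $r_g$-th powers of the ordinates of
generation $h$. These powers are fixed and nonzero, and they differ between
generations. The rows $a_h+\Gamma$ come after $\rho_{g+1}$ and are not scaled.
We can therefore adjust these rows of $P_t$, by multiples of $(y-b_t)^s$ that
tend to zero, so that $\sigma(t)P_t$ has the same jets $j_{m-1}$ as
$P^{\ge\rho_{g+1}}$ at all these points. This keeps the condition at $b_t$.

Now substitute $y^{r_g}$ for $y$ and restore the rows before $\rho_g$. Take the
$r_g$-th roots of $b_t$ as generation $g$. The substitution is a local change
of coordinate away from $y=0$, so we get points of $Y_g$ that prove the
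inclusion.

It follows that $Y_G\subseteq L^{<\rho_G}(Z)$. The set $Y_G$ is invariant under
scaling the remaining rows and contains $(0,\overline F)$.
\end{proof}

Theorem \ref{cluster} provides one very special limit point. The equality
(\ref{total}) forces a whole component of the limit to pass through it. Keep
$q=sK+1$, and put
\[
\Lambda=\{F\in V:\ y^{\ell(\alpha)}\text{ divides }F_\alpha\text{ for all }\alpha\}.
\]

We first describe the tangent spaces of $Z$. Let
$\cM=\bigoplus_{\alpha\in\cA}x^\alpha\CC[y]$. To a point of $\widetilde Z$ we
attach the $\CC[y]$-submodule
\[
M=\{F'\in\cM:\ F'_\rho(0)=0,\ F'\in I(F,p_i)\text{ for all }i\}.
\]
It contains $Q_z\cM$, so we also view it as a subspace of
$V\cong\cM/Q_z\cM$. The rows $a_0+\Gamma$ interpolate arbitrary jets at the
$p_i$. This has two consequences. First, $M$ has colength $K\tau+1$, and $y$
acts on $\cM/M$ with characteristic polynomial
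\begin{equation}\label{charpoly}
y\prod_i(y-y_i)^\tau .
\end{equation}
Second, $\widetilde Z$ is smooth and irreducible of dimension $\dim V-K\tau-1$.
By Lemma \ref{types}, its tangent space projects isomorphically onto $M$. So
$Z$ is irreducible of the same dimension, and on a dense open subset
$Z^\circ$ its tangent spaces project onto the spaces $M$.

\begin{theorem}\label{component}
The linear space $\{0\}\times\Lambda$ is an irreducible component of $L(Z)$.
\end{theorem}
\begin{proof}
Let $X$ be a component of $L(Z)$ through the point of Theorem \ref{cluster},
and let $(z,F)$ be a general point of $X$ near it. Apply Lemmas \ref{oneshot}
and \ref{lift}, and take a limit of the modules $\sigma(t)^{-1}M$ in the
Grassmannian of $V$. Scaling rows is $\CC[y]$-linear. So we obtain a submodule
$M_0$ of colength $K\tau+1$, with characteristic polynomial (\ref{charpoly}),
that contains the $V$-component of every tangent vector of $X$ at $(z,F)$.

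The variety $X$ is invariant under scaling each row. Hence
$x^\alpha F_\alpha\in M_0$ for every $\alpha$. Factor
$F_\alpha=A_\alpha U_\alpha$, where $A_\alpha$ is monic of degree
$\ell(\alpha)$ and collects the roots in a small disc around $0$. We may assume
that the disc contains all $y_i$. Then $U_\alpha$ acts invertibly on $\cM/M_0$,
so $x^\alpha A_\alpha\in M_0$. Comparing colengths by (\ref{total}), we get
\[
M_0=\bigoplus_\alpha x^\alpha A_\alpha\,\CC[y].
\]

Along any tangent vector of $X$, the derivative
$\delta F_\alpha=U_\alpha\,\delta A_\alpha+A_\alpha\,\delta U_\alpha$ is thus
divisible by $A_\alpha$. Since $\deg\delta A_\alpha<\deg A_\alpha$, this gives
$\delta A_\alpha=0$. So $A_\alpha$ is constant on $X$ near the point of Theorem
\ref{cluster}, and therefore equals $y^{\ell(\alpha)}$. Now (\ref{charpoly})
shows that $z=0$. Hence $X\subseteq\{0\}\times\Lambda$, and the two have the
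same dimension.
\end{proof}

The coefficients of $x^\alpha y^l$ with $l<\ell(\alpha)$ now serve as the
smoothing parameters. Near a general point of $\Lambda$, Lemma \ref{lift}
expresses them, and the ordinates, as holomorphic functions of $\eta$ and the
other coefficients. These functions vanish at $\eta=0$. Because the system is
regular, different clusters can be imposed together.

\begin{theorem}\label{packing}
Consider finitely many clusters $c$, possibly for different types, with data
$K_c$, $\ell_c$ and $q_c=sK_c+1$, and with a common $s$ and $H$. Let $W$ be the
space of polynomials with rows indexed by $\cA$ and
$\deg F_\alpha\le d_\alpha$. Suppose that
\begin{equation}\label{room}
d_\alpha\ge\sum_c\ell_c(\alpha)+\max_cq_c\qquad(\alpha\in\cA).
\end{equation}
Then some $F\in W$ has $K_c$ singular points of the type of $c$ for each $c$.
All these points are distinct, and together they are regular for $W$.
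\end{theorem}
\begin{proof}
Choose distinct numbers $b_c$. For $z_c\in\CC^{K_c}$, let
$\pi_c(z_c,F)\in V_c$ be the rowwise remainder of $F(x,y+b_c)$ modulo
$Q_{z_c}$. This map is holomorphic, is linear in $F$, and commutes with scaling
rows. By (\ref{room}) and Hermite interpolation, the map
\begin{equation}\label{onto}
W\longrightarrow\bigoplus_cV_c/\Lambda_c,\qquad F\mapsto(\pi_c(0,F))_c,
\end{equation}
is onto, and its kernel maps onto each single $\Lambda_c$.

Use one $\sigma(t)$ for all the varieties $Z_c$. Apply Lemma \ref{lift} to the
components $\{0\}\times\Lambda_c$, with the open sets given by $Z_c^\circ$ and a
common exponent $e$. For a general $F^0$ in the kernel of (\ref{onto}), each
point $(0,\pi_c(0,F^0))$ lies in the good open set of that lemma. Near it we
obtain a holomorphic family of submanifolds $X_c(\eta)$. Here $X_c(0)$ is open
in $\{0\}\times\Lambda_c$, and $\sigma(\eta^e)X_c(\eta)\subseteq Z_c^\circ$ for
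$\eta\ne0$.

Consider the system
\[
(z_c,\pi_c(z_c,F))\in X_c(\eta)\quad\text{for all }c,
\]
in the unknowns $z_c$ and $F$. At $\eta=0$ it has the solution $z_c=0$, $F=F^0$.
Its Jacobian there has full rank, because (\ref{onto}) is onto. So it has nearby
solutions for small $\eta\ne0$. The polynomial $\sigma(\eta^e)F$ then has the
required singular points, with ordinates close to the $b_c$.

At these solutions, the subspace $\sigma(\eta^e)^{-1}M_c$ contains the
projection of the tangent space of $X_c(\eta)$ and has the same dimension as
$\Lambda_c$. Hence it tends to $\Lambda_c$ as $\eta\to0$. The surjectivity of
(\ref{onto}) therefore persists with these subspaces in place of the
$\Lambda_c$. This implies that the points are regular for $W$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}. }
Write $\tau_i=\tau(S_i)$ and use a common $s$. Increasing $C$, we may assume
that $d$ is large. When $G$ increases by one, the cluster size $K$ grows by a
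factor of at most $\lambda+1\le\tau+1$. So each type has a cluster of size $K_i$
with
\[
\sqrt d/(\tau_i+1)\le K_i\le\sqrt d .
\]
Put $b=ms\max_iK_i+1$, $H=d-2-b$, $D=H-b$ and $d_\alpha=d-2-|\alpha|$.

Let $\theta_i\ge0$ with $\sum\theta_i\le1$. At every $\rho$ with positive entries
and $|\rho|\le D$, place
\[
N_{i,\rho}=\left\lfloor\frac{\theta_i\,(D-|\rho|)}{K_i\tau_i+1}\right\rfloor
\]
clusters of type $S_i$. Since $G\le K_i$, they satisfy $|\rho|+msG\le H$. A
cluster placed at $\rho$ contributes to the row $\alpha$ only if
$|\rho|\ge|\alpha|-b$. By (\ref{total}), the total contribution to this row is at
most $D-|\alpha|+b=d_\alpha-b$. Thus (\ref{room}) holds.

We have $\sum_\rho(D-|\rho|)=\binom Dn$, and there are at most $d^{n-1}$ choices
of $\rho$. The number $k_i'=K_i\sum_\rho N_{i,\rho}$ of points of type $S_i$
therefore satisfies
\[
k_i'\tau_i\ \ge\ \theta_i\binom Dn\frac{K_i\tau_i}{K_i\tau_i+1}-K_i\tau_id^{\,n-1}
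\ \ge\ \theta_i\frac{d^n}{n!}-C_1d^{\,n-1/2},
\]
where $C_1$ depends only on $n$ and the types. Take $C\ge rC_1$ and
$\theta_i=n!\,d^{-n}(k_i\tau_i+C_1d^{\,n-1/2})$. Then (\ref{sufficient}) gives
$\sum\theta_i\le1$, and $k_i'\ge k_i$. By Theorem \ref{packing}, there is a
polynomial $F$ of degree at most $d-2$ with $k_i$ selected points of type $S_i$
for each $i$. These points are regular for the polynomials of degree at most
$d-2$.

It remains to obtain irreducibility and to remove all other singular points. If
$n=2$, add $\delta(y^d+x^{d-1})$ to $F$ for a small $\delta\ne0$. By regularity,
a small correction of degree at most $d-2$ restores the selected singularities.
The resulting curve meets the line at infinity in a single point and is smooth
there. So it is reduced and irreducible, and so are all nearby curves.

For any $n$, let $\mathcal N$ be the manifold of nearby forms of degree $d$,
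together with their selected singular points. At a point of $\mathcal N$, let
$\mathcal J$ be the ideal sheaf given by the ideals $I(F,p_i)$. The tangent space
of $\mathcal N$ there is $H^0(\mathcal J(d))$. Regularity is an open condition, so
$H^1(\mathcal J(d-2))=0$. By Castelnuovo--Mumford regularity, $\mathcal J(d)$ is
generated by global sections.

Suppose that every member of $\mathcal N$ had a further singular point $p$. By
Sard's theorem, $p$ could be chosen holomorphically on some open subset of
$\mathcal N$. Differentiating $F(p)=0$, and using that $p$ is singular, we would
find that every section of $\mathcal J(d)$ vanishes at $p$. This is a
contradiction. Hence some member has only the selected singular points. For
$n\ge3$ it is irreducible, because its singularities are isolated. Its singular
points are regular, so the family is T-smooth there.\hfill$\square$

\begin{example}\rm
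Let $S$ be the topological type of an ordinary $5$-fold point of a plane curve.
Its Milnor number is $16$ and $\tau(S)=13$. Prescribing multiplicity $5$ at a
fixed point takes $15$ linear conditions. The table gives the leading term of the
number of such points obtained by each method.
\begin{center}
\begin{tabular}{|l|c|}\hline
universal bound of \cite{Sh04} & $d^2/144$\\ \hline
interpolation at general points \cite{AH} & $d^2/30$\\ \hline
Theorem \ref{main} & $d^2/26$\\ \hline
upper bound (\ref{necessary}) & $d^2/26$\\ \hline
\end{tabular}
\end{center}
\end{example}

\begin{remark}\rm
The constant $C$ depends on the types, so Theorem \ref{main} does not replace the
bounds of \cite{GLS98,Sh04} when the singularities grow with $d$. For simple
singularities the error term $O(d^{n-1})$ is known \cite{SW,We}. We do not know
whether it holds for all types.
\end{remark}

\begin{thebibliography}{99}
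\bibitem{AH} J. Alexander, A. Hirschowitz, An asymptotic vanishing theorem for
generic unions of multiple points, Invent. Math. 140 (2000) 303--325.
\bibitem{Fu} W. Fulton, Intersection Theory, 2nd ed., Springer, 1998.
\bibitem{GLS98} G.-M. Greuel, C. Lossen, E. Shustin, Plane curves of minimal
degree with prescribed singularities, Invent. Math. 133 (1998) 539--580.
\bibitem{GLS07} G.-M. Greuel, C. Lossen, E. Shustin, Introduction to
Singularities and Deformations, Springer, 2007.
\bibitem{GS} G.-M. Greuel, E. Shustin, Plane algebraic curves with prescribed
singularities, arXiv:2008.02640.
\bibitem{Ha} A. Hirano, Constructions of plane curves with cusps, Saitama Math.
J. 10 (1992) 21--24.
\bibitem{Hi} A. Hirschowitz, La m\'ethode d'Horace pour l'interpolation \`a
plusieurs variables, Manuscripta Math. 50 (1985) 337--388.
\bibitem{LZ} N. Li, L. Zhi, Verified error bounds for isolated singular solutions
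of polynomial systems: case of breadth one, Theoret. Comput. Sci. 479 (2013)
163--173.
\bibitem{MS} E. Miller, B. Sturmfels, Combinatorial Commutative Algebra,
Springer, 2005.
\bibitem{RG} S. M. Rump, S. Graillat, Verified error bounds for multiple roots of
systems of nonlinear equations, Numer. Algorithms 54 (2010) 359--377.
\bibitem{Se} F. Severi, Vorlesungen \"uber algebraische Geometrie, Anhang F,
Teubner, 1921.
\bibitem{Sh93} E. Shustin, Real plane algebraic curves with prescribed
singularities, Topology 32 (1993) 845--856.
\bibitem{Sh04} E. Shustin, Analytic order of singular and critical points, Trans.
Amer. Math. Soc. 356 (2004) 953--985; arXiv:math/0209043.
\bibitem{SW} E. Shustin, E. Westenberger, Projective hypersurfaces with many
singularities of prescribed types, J. London Math. Soc. 70 (2004) 609--624.
\bibitem{St} B. Sturmfels, Gr\"obner Bases and Convex Polytopes, Amer. Math.
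Soc., 1996.
\bibitem{Wa} J. Wahl, Equisingular deformations of plane algebroid curves, Trans.
Amer. Math. Soc. 193 (1974) 143--170.
\bibitem{We} E. Westenberger, Real hypersurfaces with many simple singularities,
Rev. Mat. Complut. 18 (2005) 455--464.
\end{thebibliography}
\end{document}
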